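\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\begin{document}

\title[An $L^2$ approach to restriction]{An $L^2$ approach to the
restriction theorem of Tao, Vargas and Vega}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B10, 42B20}
\keywords{Restriction conjecture, bilinear estimates, oscillatory integrals}

\begin{abstract}
Tao, Vargas and Vega proved a restriction theorem for elliptic surfaces in
$\R^3$ for $q>34/9$, and a scale-invariant one for $q>4-\frac5{27}$. We give
a short self-contained proof of both, in the larger range $q>10/3$. A change
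of variables reduces the underlying bilinear estimate to the $L^2$ bound for
a non-degenerate oscillatory integral. No wave packets, Kakeya estimates,
induction on scales or $\varepsilon$-removal are used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim in this note is to derive the main theorem of Tao, Vargas and Vega
\cite[Theorem 4.1]{TVV} from Plancherel's theorem, integration by parts and
Marcinkiewicz interpolation. We obtain the sharp $(L^p,L^q)$ restriction
theorem in three dimensions for all $q>10/3$, which contains both conclusions
of their theorem. This range has been known since the work of Tao \cite{Tao};
the contribution here is the proof. It combines the dyadic decomposition of
Tomas \cite{Tomas}, the bilinear point of view of \cite{TVV}, and
H\"ormander's $L^2$ estimate \cite{Hor}.

In Section \ref{bil-sec} we recall the known results and prove a bilinear
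estimate, which bounds one wave in $L^2$ on the set where a second wave is
large. In Section \ref{app-sec} we deduce the restriction theorem by means of
a pointwise inequality and parabolic scaling. Tao's bilinear theorem in $\R^3$
is obtained there as a by-product. Section \ref{rem-sec} compares the argument
with earlier ones. The Appendix contains the two textbook results that we need,
with a proof of H\"ormander's estimate.

\section{Bilinear restriction estimates}\label{bil-sec}

Fix\footnote{The constants implicit in $\lesssim$ and $O(\cdot)$ depend only
on $A$ and on the Lebesgue exponents.} $A>0$, and put $Q=[-1,1]^2$. As in
\cite{TVV}, a phase $\Phi:Q\to\R$ is called \emph{elliptic} if
$\|\Phi\|_{C^N}\le A$, $\Phi(0)=0$, $\nabla\Phi(0)=0$, and the eigenvalues of
$\nabla^2\Phi$ are everywhere within $\epsilon_0$ of $1$. Here $N$ is large and
$\epsilon_0$ is small; for us $N=6$ and $\epsilon_0=\frac1{20}$ are enough. Up
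to affine maps, the sphere is covered by finitely many graphs of such phases.

We write $e(t)=e^{2\pi it}$, $\hat h(\zeta)=\int h(x)e(-x\cdot\zeta)\,dx$, and
\[
\Sigma(\xi)=(\xi,\Phi(\xi)),\qquad
Ef(x)=\int e(x\cdot\Sigma(\xi))f(\xi)\,d\xi\quad(x\in\R^3).
\]
The adjoint restriction operator of \cite{TVV} is $\Re^*f(x)=Ef(-x)$. We keep
the notation $R^*(p\to q)$ for the inequality
$\|Ef\|_{L^q(\R^3)}\lesssim\|f\|_{L^p(Q)}$, and $R^*_s(q)$ for its case
$p'=q/2$, the \emph{sharp line}. The restriction conjecture asks for
$R^*(p\to q)$ when $q>3$ and $p'\le q/2$. Table \ref{known} lists some of the
progress on it.\footnote{Not all of these results were stated for general
elliptic phases.}

\begin{table}[ht]
\begin{tabular}{lll}
1.& $R^*_s(4)$ & Tomas, Stein, Sj\"olin; see \cite{Tomas,Stein}\\
2.& $R^*(q\to q)$, $q>58/15$ & Bourgain, 1991 \cite{B91}\\
3.& $R^*(q\to q)$, $q>42/11$ & Wolff, 1995 \cite{W95}\\
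4.& $R^*(p\to q)$, $p>170/77$, $q>34/9$ & Tao, Vargas, Vega, 1998 \cite{TVV}\\
5.& $R^*_s(q)$, $q>4-5/27$ & Tao, Vargas, Vega, 1998 \cite{TVV}\\
6.& $R^*_s(q)$, $q>10/3$ & Tao, 2003 \cite{Tao}, with \cite{TVV}\\
7.& $R^*(\infty\to q)$, $q>56/17$ & Bourgain, Guth, 2011 \cite{BG}\\
8.& $R^*_s(q)$, $q>13/4$ & Guth, 2016 \cite{Guth}, with \cite{Sh,Kim}\\
9.& $R^*(q\to q)$, $q>22/7$ & Wang, Wu, 2024 \cite{WW}\\
10.& $R^*(q\to q)$, $q>3$ & announced by OpenAI, 2026 \cite{OAI}
\end{tabular}
\medskip
\caption{Some restriction theorems in $\R^3$. We prove line 6, and hence
lines 4 and 5.}\label{known}
\end{table}

Lines 4--6 rest on estimates for $Ef\,Eg$ with $f$ and $g$ supported on
separated squares. We shall use a bilinear estimate in which $Eg$ enters only
through the domain of integration.

\begin{theorem}\label{level}
Let $Q_1,Q_2\subset\R^2$ be unit squares whose centres satisfy
$|c_1-c_2|\ge10$. Let $D$ be a convex open set containing the discs $B(c_1,5)$
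and $B(c_2,5)$, and suppose that $\Phi:D\to\R$ obeys
\begin{equation}\label{phase}
\|\Phi\|_{C^6(D)}\le A,\qquad \|\nabla^2\Phi-I\|\le\tfrac1{10}\ \text{ on }D.
\end{equation}
Then for all $f\in L^2(Q_1)$, $g\in L^2(Q_2)$ and $\lambda>0$,
\begin{equation}\label{weighted}
\int_{\{|Eg|>\lambda\}}|Ef|^2\,dx\lesssim
\lambda^{-4/3}\|f\|_2^2\,\|g\|_2^{4/3}.
\end{equation}
\end{theorem}

By Chebyshev's inequality, \eqref{weighted} implies
\begin{equation}\label{both}
|\{|Ef|>\lambda\}\cap\{|Eg|>\lambda\}|\lesssim
\lambda^{-10/3}\|f\|_2^2\,\|g\|_2^{4/3},
\end{equation}
and this is the form needed for the linear theorem.

\subsection{Proof of Theorem \ref{level}}
Following Tomas, we dualize and split the surface measure into pieces of
thickness $1/R$. The piece of thickness $1/R$ costs a factor $R$ on $L^2$. We
will show that it gains $R^{-1/2}$ instead on functions that contain $Eg$ as a
factor. Balancing the two bounds gives the theorem.

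Normalize $\|g\|_2=1$ and write $G=Eg$. For $i=1,2$ take a standard bump
function $\psi_i\ge0$ which equals $1$ on $Q_i$ and is supported in $B(c_i,1)$.
Since $\int Ef\,\bar h=\int f(\xi)\overline{\hat h(\Sigma(\xi))}\,d\xi$, it is
enough to prove
\begin{equation}\label{dual}
\int\psi_1(\xi)\,|\hat h(\Sigma(\xi))|^2\,d\xi\lesssim\lambda^{-4/3}\|h\|_2^2
\end{equation}
for bounded, compactly supported $h$ which vanish outside $\{|G|>\lambda\}$.
Indeed, we may then apply Cauchy--Schwarz with $h$ equal to the restriction of
$Ef$ to $\{|G|>\lambda\}\cap B(0,L)$, and let $L\to\infty$.

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. The function
$\beta(t)=\chi(t)-\chi(2t)$ is supported in $\frac12\le|t|\le2$. For $R>0$ and
$(\xi,\tau)\in\R^2\times\R$ define
\begin{align*}
\mu_R(\xi,\tau)&=R\,\psi_1(\xi)\int\chi(t)\,e\big(Rt(\tau-\Phi(\xi))\big)\,dt,\\
m_R(\xi,\tau)&=(\mu_R-\mu_{R/2})(\xi,\tau)
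=R\,\psi_1(\xi)\int\beta(t)\,e\big(Rt(\tau-\Phi(\xi))\big)\,dt.
\end{align*}
As $R\to\infty$, $\mu_R$ is $\psi_1(\xi)$ times an approximate identity in
$\tau-\Phi(\xi)$. Since $\hat h$ is bounded and continuous, for any $R_0>0$ we
therefore have
\begin{equation}\label{split}
\int\psi_1(\xi)\,|\hat h(\Sigma(\xi))|^2\,d\xi
=\int_{\R^3}\mu_{R_0}|\hat h|^2+\sum_{k\ge1}\int_{\R^3}m_{2^kR_0}|\hat h|^2.
\end{equation}
The first term is $O(R_0\|h\|_2^2)$ by Plancherel's theorem, because
$|\mu_{R_0}|\lesssim R_0$. The others are controlled by the next estimate.

\begin{proposition}\label{gain}
For all $R>0$ and $u\in L^1\cap L^2(\R^3)$,
\[
\Big|\int_{\R^3}m_R\,|\widehat{uG}|^2\Big|\lesssim R^{-1/2}\|u\|_2^2.
\]
\end{proposition}

Assume this for the moment. By the support condition on $h$ we can write $h=uG$
with $|u|\le|h|/\lambda$. Summing a geometric series, we bound \eqref{split} by
a constant times
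\[
\big(R_0+\lambda^{-2}R_0^{-1/2}\big)\|h\|_2^2 .
\]
The choice $R_0=\lambda^{-4/3}$ gives \eqref{dual}. \qed

\subsection{Proof of Proposition \ref{gain}}
We have $\widehat{uG}(\zeta)=\int g(\eta)\hat u(\zeta-\Sigma(\eta))\,d\eta$, so
the quantity to be estimated is the absolutely convergent integral
\[
\iiint m_R(\zeta)\,g(\eta)\,\hat u(\zeta-\Sigma(\eta))\,
\overline{g(\eta')}\;\overline{\hat u(\zeta-\Sigma(\eta'))}
\,d\zeta\,d\eta\,d\eta'.
\]
The main step of the paper is the substitution
\[
\zeta=\kappa+\Sigma(\eta)+\Sigma(\eta'),
\]
after which each copy of $\hat u$ depends on the variable of the \emph{other}
copy of $g$. If we put
$a_\kappa(\eta)=g(\eta)\,\overline{\hat u(\kappa+\Sigma(\eta))}$, the integral
becomes
\[
\int_{\R^3}\Big(\iint m_R\big(\kappa+\Sigma(\eta)+\Sigma(\eta')\big)\,
a_\kappa(\eta)\overline{a_\kappa(\eta')}\,d\eta\,d\eta'\Big)\,d\kappa .
\]
By Fubini and Plancherel,
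$\int\|a_\kappa\|_2^2\,d\kappa=\|g\|_2^2\|u\|_2^2=\|u\|_2^2$. Thus it suffices
to show that
\begin{equation}\label{radon}
\Big|\iint m_R\big(\kappa+\Sigma(\eta)+\Sigma(\eta')\big)\,
a(\eta)\overline{a(\eta')}\,d\eta\,d\eta'\Big|\lesssim R^{-1/2}\|a\|_2^2
\end{equation}
for all $a\in L^2(Q_2)$, uniformly in $\kappa=(\omega,\sigma)\in\R^2\times\R$.

Write $\xi=\omega+\eta+\eta'$ and
$\phi(\eta,\eta')=\Phi(\eta)+\Phi(\eta')-\Phi(\xi)$. The kernel in
\eqref{radon} is
\[
R\,\psi_1(\xi)\int\beta(t)\,e(Rt\sigma)\,e(Rt\phi(\eta,\eta'))\,dt .
\]
Substitute $t=s+s'$ and average over $s'\in[0,1]$; only $|s|\le3$ contributes.
In the variables $y=(\eta,s)$, $y'=(\eta',s')$ the integral in \eqref{radon}
then takes the form
\begin{equation}\label{oio}
R\iint_{\R^3\times\R^3}e(R\,\Theta(y,y'))\,b(y,y')\,a_1(y)\,a_2(y')\,dy\,dy',
\end{equation}
where
\begin{gather*}
\Theta=(s+s')\,\phi(\eta,\eta'),\qquad
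b=\psi_1(\xi)\,\psi_2(\eta)\,\psi_2(\eta')\,\beta(s+s')\,\chi(s'),\\
a_1(y)=a(\eta)\,e(Rs\sigma)\one_{[-3,3]}(s),\qquad
a_2(y')=\overline{a(\eta')}\,e(Rs'\sigma)\one_{[0,1]}(s').
\end{gather*}
Clearly $\|a_1\|_2\|a_2\|_2\lesssim\|a\|_2^2$. The support of $b$ has diameter
$O(1)$, and $b$ and $\Theta$ have $C^6$ norm $O(1)$ on its $1$-neighbourhood.
So H\"ormander's estimate (Lemma \ref{horm} in the Appendix) bounds \eqref{oio}
by $O(R\cdot R^{-3/2}\|a\|_2^2)$, as required, provided that the mixed Hessian
of $\Theta$ is uniformly non-degenerate on the support of $b$.

To check this, put
\[
H=\nabla^2\Phi(\xi),\qquad v=\nabla\Phi(\eta)-\nabla\Phi(\xi),\qquad
v'=\nabla\Phi(\eta')-\nabla\Phi(\xi).
\]
With $t=s+s'$ we compute
\begin{equation}\label{det}
\det\partial_y\partial_{y'}\Theta
=\det\begin{pmatrix}-tH&v\\ (v')^{T}&0\end{pmatrix}
=t\,(\det H)\,\langle H^{-1}v,v'\rangle .
\end{equation}
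Let $w=c_2-c_1$, so that $|w|\ge10$. On the support of $b$ we have
$|t|\ge\frac12$ and $|\eta-\xi-w|\le2\le|w|/5$. By \eqref{phase} and the
convexity of $D$ we also have $|v-(\eta-\xi)|\le|\eta-\xi|/10$. Hence
$|v-w|\le|w|/3$, and in the same way $|v'-w|\le|w|/3$. Since
$\|H^{-1}-I\|\le\frac19$, it follows that
\[
\langle H^{-1}v,v'\rangle\ge\langle v,v'\rangle-\tfrac19|v||v'|
\ge\big(\tfrac29-\tfrac{16}{81}\big)|w|^2\ge2 .
\]
Finally $\det H\ge(9/10)^2$, so \eqref{det} is at least $\frac12$ in absolute
value. This proves \eqref{radon}, and with it Proposition \ref{gain} and
Theorem \ref{level}. \qed

\section{Applications}\label{app-sec}

We can now prove the restriction theorem.

\begin{theorem}\label{main}
Let $\Phi$ be elliptic. Then $R^*(p\to q)$ holds whenever $q>\frac{10}3$ and
$p'\le q/2$. In particular, $R^*(p\to q)$ holds for $p>\frac{170}{77}$,
$q>\frac{34}9$, and $R^*_s(q)$ holds for $q>4-\frac5{27}$.
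\end{theorem}

The second sentence is \cite[Theorem 4.1]{TVV}. It follows from the first
because $4-\frac5{27}>\frac{34}9>\frac{10}3$, and because $p>\frac{170}{77}$
gives $p'<\frac{170}{93}<\frac{17}9$.

\subsection{Proof of Theorem \ref{main}}
It suffices to prove the restricted weak-type estimate
\begin{equation}\label{rwt}
|\{|E\one_\Omega|>\lambda\}|\lesssim\lambda^{-10/3}|\Omega|^{4/3}
\end{equation}
for all $\lambda>0$ and all measurable $\Omega\subset Q$ of positive measure.
Indeed, \eqref{rwt} corresponds to the point $(p,q)=(\frac52,\frac{10}3)$ of
the sharp line. Interpolating with the trivial bound
$\|Ef\|_\infty\le\|f\|_1$ (Lemma \ref{marc}) gives $R^*_s(q)$ for $q>\frac{10}3$,
since $p\le q$ there. H\"older's inequality on $Q$ then gives all larger $p$.

Extend $\Phi$ to $\R^2$ with $C^6$ norm $O(1)$, for instance by higher order
reflection in the sides of $Q$ and a cutoff. There is a dyadic number
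$0<\delta_0\le1$, depending only on $A$, such that
$\|\nabla^2\Phi-I\|\le\frac1{10}$ within distance $100\delta_0$ of $Q$. After
cutting $\Omega$ into $O(1)$ pieces, we may assume that it lies in one dyadic
square $U_0\subset Q$ of side $\delta_0$.

Let $\delta_j=2^{-j}\delta_0$, and let $\D_j$ be the partition of $U_0$ into
dyadic squares of side $\delta_j$. For $\tau,\tau'\in\D_j$ write
$\tau\sim\tau'$ if the $\ell^\infty$ distance between their centres lies in
$[10\delta_j,40\delta_j]$. Put $F_U=E\one_{\Omega\cap U}$ and
\[
M_j(x)=\max_{\tau,\tau'\in\D_j:\ \tau\sim\tau'}
\min\big(|F_\tau(x)|,|F_{\tau'}(x)|\big),
\]
with $M_j=0$ if there is no such pair. The passage to the bilinear setting is
made by the following form of the broad--narrow argument of Bourgain and Guth
\cite{BG}. Its constant does not grow with the number of scales.

\begin{lemma}\label{pointwise}
For every $x\in\R^3$ we have $|E\one_\Omega(x)|\le38^2\sum_{j\ge1}M_j(x)$.
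\end{lemma}

\begin{proof}
Fix $x$. We construct sets $U_0\supset U_1\supset\cdots$ such that $U_j$ is a
non-empty union of squares of $\D_j$ and lies in an axis-parallel square of side
$19\delta_j$. Given $U_{j-1}$, note that it consists of at most $38^2$ squares
$\tau\in\D_j$. Let $\tau_j$ be one of them for which $|F_\tau(x)|$ is largest.
Let $U_j$ be the union of those whose centres are at $\ell^\infty$ distance at
most $9\delta_j$ from the centre of $\tau_j$.

Each discarded square $\tau$ satisfies $\tau\sim\tau_j$ and
$|F_\tau(x)|\le|F_{\tau_j}(x)|$, so that $|F_\tau(x)|\le M_j(x)$. Hence
\[
|F_{U_{j-1}}(x)-F_{U_j}(x)|\le38^2M_j(x).
\]
Now sum in $j$, using $F_{U_0}=E\one_\Omega$ and $|F_{U_j}(x)|\le|U_j|\to0$.
\end{proof}

We estimate $M_j$ by parabolic scaling, as in \cite{TVV}. Let $\tau\sim\tau'$
have side $\delta=\delta_j$, and let $c$ be the centre of $\tau$. The phase
\[
\tilde\Phi(\xi)=\delta^{-2}\big(\Phi(c+\delta\xi)-\Phi(c)
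-\delta\,\xi\cdot\nabla\Phi(c)\big)
\]
obeys \eqref{phase} on $D=B(0,100)$, with $A$ replaced by a constant that
depends only on $A$. Let $\tilde E$ be the corresponding operator, and set
$f(\xi)=\one_{\Omega\cap\tau}(c+\delta\xi)$ and
$g(\xi)=\one_{\Omega\cap\tau'}(c+\delta\xi)$. These functions are supported on
unit squares as in Theorem \ref{level}, and
\[
\|f\|_2=\delta^{-1}|\Omega\cap\tau|^{1/2},\qquad
\|g\|_2=\delta^{-1}|\Omega\cap\tau'|^{1/2}.
\]
Moreover $|F_\tau|=\delta^2|\tilde Ef|\circ L$ and
$|F_{\tau'}|=\delta^2|\tilde Eg|\circ L$, where the linear map
\[
L(\underline x,x_3)=\big(\delta\underline x+\delta x_3\nabla\Phi(c),\,
\delta^2x_3\big)
\]
has determinant $\delta^4$. Thus \eqref{both} gives
\begin{align*}
|\{\min(|F_\tau|,|F_{\tau'}|)>\lambda\}|
&\lesssim\delta^{-4}(\delta^{-2}\lambda)^{-10/3}\|f\|_2^2\|g\|_2^{4/3}\\
&=\lambda^{-10/3}\delta^{-2/3}\,|\Omega\cap\tau|\,|\Omega\cap\tau'|^{2/3}.
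\end{align*}

Write $|\Omega|=r^2$ and $\theta_j=\min(\delta_j/r,\,r/\delta_j)$. We have
$|\Omega\cap\tau'|\le\min(\delta_j,r)^2$, and each $\tau$ is paired with $O(1)$
squares $\tau'$. Summing over the pairs, we obtain
\begin{equation}\label{scale}
|\{M_j>\lambda\}|\lesssim\lambda^{-10/3}\delta_j^{-2/3}\,r^2\min(\delta_j,r)^{4/3}
=\lambda^{-10/3}|\Omega|^{4/3}\,\theta_j^{2/3}.
\end{equation}
The numbers $\theta_j$ decay geometrically away from the scale
$\delta_j\approx r$, so $\sum_j\theta_j^{1/10}\lesssim1$. By Lemma
\ref{pointwise} there is therefore an absolute constant $c_0>0$ such that
$|E\one_\Omega(x)|>\lambda$ forces $M_j(x)>c_0\theta_j^{1/10}\lambda$ for some
$j$. Applying \eqref{scale} at these heights, we conclude that
\[
|\{|E\one_\Omega|>\lambda\}|\lesssim
\lambda^{-10/3}|\Omega|^{4/3}\sum_j\theta_j^{2/3-1/3}
\lesssim\lambda^{-10/3}|\Omega|^{4/3}.
\]
This is \eqref{rwt}. \qed

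\medskip
In \cite{TVV} the main theorem is also used to bound $Ef\,Eg$ in $L^q$ for $L^2$
data when $q>2-\frac5{69}$. Theorem \ref{level} gives this too, in the range
$q>\frac53$ due to Tao \cite{Tao}.

\begin{corollary}\label{km}
Let $\Phi$ be elliptic, and let $f,g$ be supported on squares in $Q$ whose
distance apart is comparable to $1$. Then
\[
|\{|Ef\,Eg|>\lambda\}|\lesssim\lambda^{-5/3}\big(\|f\|_2\|g\|_2\big)^{5/3}
\]
for all $\lambda>0$, and $\|Ef\,Eg\|_q\lesssim\|f\|_2\|g\|_2$ for all
$q>\frac53$.
\end{corollary}

\begin{proof}
Cut the supports along a dyadic grid of small fixed side and rescale. This
reduces us to $O(1)$ pairs in the setting of Theorem \ref{level}. Normalize
$\|f\|_2=\|g\|_2=1$. Applying \eqref{weighted} in both orders, we find
\[
|\{|Ef|>\lambda_1\}\cap\{|Eg|>\lambda_2\}|\lesssim
(\lambda_1\lambda_2)^{-5/3}\min(\lambda_1/\lambda_2,\lambda_2/\lambda_1)^{1/3}.
\]
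The set $\{|Ef\,Eg|>\lambda\}$ is covered by the sets on the left with
$\lambda_1=2^k\lambda^{1/2}$, $\lambda_2=2^{-k-1}\lambda^{1/2}$,
$k\in\mathbf Z$. Summing in $k$ proves the first claim. The second follows
because $Ef\,Eg$ is also $O(1)$ pointwise.
\end{proof}

\section{Further remarks}\label{rem-sec}

The original proof in \cite{TVV} needs a bilinear form of Wolff's Kakeya
argument \cite{W95}, the $12/7$ estimate of \cite{MVV}, and Bourgain's methods
\cite{B91} for improving and globalizing local estimates. A more economical
known route combines Tao's bilinear theorem \cite{Tao} with the
bilinear-to-linear theorem of \cite{TVV}. Tao's proof, which builds on Wolff's
work on the cone \cite{W01}, involves a wave packet decomposition, dyadic
pigeonholing, an incidence count for tubes, an induction on scales and an
$\varepsilon$-removal lemma. Here Proposition \ref{gain} does the work of all
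these steps. Lemma \ref{pointwise} replaces the Whitney decomposition and the
quasi-orthogonality lemma of \cite{TVV}.

The closest earlier arguments are those of \cite{Tao} and \cite{TVV}.
Proposition \ref{gain} was suggested by the way Tao combines an $L^2$
computation on small balls with the transversality of one family of tubes to
cones formed by the other. Estimate \eqref{radon} is the classical $L^2$
smoothing of a Radon transform with rotational curvature, and adding a variable
to prove it is a standard device; see \cite[Chapter XI]{Stein}. A similar Radon
transform appears in the proof of \cite[Theorem 2.3]{TVV}, where its $L^p$
improving property is used. The quantity $\langle H^{-1}v,v'\rangle$ in
\eqref{det} is the one in the separation conditions of S.~Lee \cite{SLee} and
Vargas \cite{Var}. Optimizing the cut in \eqref{split} is a device of Bourgain
\cite{B85}, and the summation about the scale $|\Omega|^{1/2}$ follows
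\cite{TVV}. We have not found the inequality \eqref{weighted}, or the
substitution which proves it, in the literature.

The squashed caps of \cite[Section 2]{TVV} show that the exponent $10/3$ in
\eqref{both} cannot be lowered, so this argument does not reach lines 7--10 of
Table \ref{known}. For the strong-type endpoint $q=5/3$ of Corollary \ref{km} on
the paraboloid, see the preprint of J.~Lee \cite{JLee}.

\section{Appendix: Two standard estimates}

The first is H\"ormander's theorem \cite{Hor}. We include the usual proof, to
make the dependence of the constant explicit.

\begin{lemma}\label{horm}
Let $b$ be a function on $\R^3\times\R^3$ with $\|b\|_{C^4}\le K$, whose support
has diameter at most $K$. Let $\Theta$ be real, with $C^6$ norm at most $K$ on
the $1$-neighbourhood of this support. Suppose that
$|\det\partial_y\partial_{y'}\Theta|\ge1/K$ on the support of $b$. Then for all
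$R>0$ the operator
\[
Ta(y)=\int e(R\,\Theta(y,y'))\,b(y,y')\,a(y')\,dy'
\]
has norm at most $C_KR^{-3/2}$ on $L^2(\R^3)$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $K$. By a partition of unity we may
assume that $b$ is supported in a product $V\times V'$ of balls of small radius
$\rho=\rho(K)$, which meets the original support. On $V\times V'$ the mixed
Hessian of $\Theta$ is within $O(\rho)$ of a fixed matrix whose inverse has norm
$O(1)$. Hence, if $\rho$ is small enough, then for distinct $y,z\in V$ the
function
\[
\Psi(y')=\frac{\Theta(y,y')-\Theta(z,y')}{|y-z|}
\]
satisfies $|\nabla\Psi|\gtrsim1$ on $V'$ and $\|\Psi\|_{C^5(V')}\lesssim1$. The
kernel of $TT^*$ is
\[
\int e\big(R|y-z|\Psi(y')\big)\,b(y,y')\overline{b(z,y')}\,dy' .
\]
The trivial bound and four integrations by parts show that it is
$O((1+R|y-z|)^{-4})$. Schur's test now gives $\|TT^*\|\lesssim R^{-3}$.
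\end{proof}

The second is the Marcinkiewicz interpolation theorem in its restricted
weak-type form; see \cite[Chapter V, Theorem 3.15]{SW}. As usual
$L^{\infty,\infty}=L^\infty$.

\begin{lemma}\label{marc}
Let $1\le p_0<p_1<\infty$ and $1\le q_1<q_0\le\infty$. Suppose that a linear
operator $T$ satisfies
$\|T\one_\Omega\|_{L^{q_i,\infty}}\le K|\Omega|^{1/p_i}$ for $i=0,1$ and all sets
$\Omega$ of finite measure. If $(\frac1p,\frac1q)$ lies strictly between
$(\frac1{p_0},\frac1{q_0})$ and $(\frac1{p_1},\frac1{q_1})$ on the segment
joining them, and $p\le q$, then $T$ extends to a bounded operator from $L^p$ to
$L^q$, with norm at most $K$ times a constant depending only on the exponents.
\end{lemma}

\end{document}
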